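\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\sT}{\mathsf T}
\newcommand{\sa}{\mathsf a}
\newcommand{\fp}{\mathsf p}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Well-posedness for liquid and gaseous bodies with free boundary in general relativity}
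\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Einstein's equations coupled to a perfect fluid that fills a bounded region and is surrounded by vacuum. We prove local existence and geometric uniqueness, without symmetry, for equations of state that may depend on the entropy. The result covers liquids under the Taylor sign condition, and gases with a physical vacuum boundary for every adiabatic index. The theorem of Hao, Huo and Miao treats barotropic liquids. Our solutions are conormal to the free boundary and are obtained by a Nash--Moser iteration. We also construct admissible data for which the exterior field and the boundary are arbitrary small perturbations of those of a static star.
\end{abstract}
\maketitle

\section{Introduction}
A body of perfect fluid, occupying a spacetime region $\Omega$ and surrounded by vacuum, obeys Einstein's equations
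\begin{equation}\label{einstein}
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}=T_{\mu\nu},\qquad T_{\mu\nu}=\chi_\Omega\big((\rho+p)u_\mu u_\nu+pg_{\mu\nu}\big).
\end{equation}
Here $\rho$ is the energy density, $p$ the pressure and $u$ the unit four-velocity. Let $n$ be the particle density, $s$ the entropy per particle and $h=(\rho+p)/n$ the enthalpy. We write $h=h_0(s)+\sigma$, where $h_0(s)$ is the enthalpy at zero pressure, and take $(\sigma,s)$ as independent variables. The equation of state is
\begin{equation}\label{eos}
p=\sigma^{\alpha+1}\hat p(\sigma,s),\qquad n=\pa_\sigma p,\qquad \rho=nh-p,\qquad 0<n\le h\,\pa_\sigma n\quad\text{for }\sigma>0.
\end{equation}
The exponent $\alpha\ge0$ is any real number, and $h_0,\hat p$ are smooth and positive on $[0,\sigma_{\max})\times\R$. The formula for $n$ is the first law of thermodynamics. The inequality says that the sound speed $\eta=(n/(h\pa_\sigma n))^{1/2}$ is at most $1$. Note that
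\[
n=\sigma^\alpha\hat n(\sigma,s),\qquad n^{-1}dp=d\sigma+\sigma\vartheta(\sigma,s)\,ds,
\]
with $\hat n>0$ and $\vartheta$ smooth up to $\sigma=0$. The fluid equations in $\Omega$ are
\begin{equation}\label{euler}
u(s)=0,\qquad \nabla_\mu(nu^\mu)=0,\qquad \nabla_u(hu_\mu)+n^{-1}\pa_\mu p=0 .
\end{equation}

The fluid is a \emph{liquid} if $\alpha=0$ and a \emph{gas} if $\alpha>0$. The barotropic model of \cite{HHM} is the case where $\alpha=0$, $h_0=1$ and $\hat p$ is independent of $s$. The ideal gas $p=e^sn^\gamma$, $\rho=n+p/(\gamma-1)$, and the polytrope $p=\rho^\gamma$ have $\alpha=1/(\gamma-1)$. The degenerate Fermi gas has $\alpha=3/2$.

\subsection{Model setup and statement of the main result}
Let $B\subset\R^3$ be a bounded open set with smooth boundary, not necessarily connected. We use coordinates $(t,y)$ in which $\Omega=\{y\in B\}$, so that the free boundary is $\cS=\{y\in\pa B\}$. Let $r(y)$ be smooth, positive in $B$, negative outside $\overline B$, and equal to the signed distance in a collar of $\pa B$. In the collar we use coordinates $(r,y^A)$, $A=1,2$. The boundary conditions are
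\begin{equation}\label{bc}
\sigma=0\ \text{ on }\cS,\qquad u\ \text{ is tangent to }\cS,\qquad \sigma\ge c_0r\ \text{ in }\Omega,
\end{equation}
for some $c_0>0$. The last one is the Taylor sign condition for a liquid and the physical vacuum condition for a gas.

The curvature behaves like $r_+^\alpha:=\chi_Br^\alpha$, so the solution is not smooth across $\cS$. If $\alpha$ is not an integer, it is not smooth up to $\cS$ from the inside either. We therefore use conormal spaces. Let $Z$ range over $\pa_t$ and a finite set of generators of the smooth vector fields on $\R^3$ tangent to $\pa B$. In the collar these amount to $\pa_t$, $\pa_A$ and $r\pa_r$. Set
\[
\cA^j_k=\{f:\ Z^\beta f\in W^{j,\infty}\ \text{ for }|\beta|\le k\}.
\]
We call $k$ the \emph{order}. Observe that $r_+^\alpha\in\cA^0_\infty$ for every $\alpha\ge0$.

\begin{definition}\label{def}
A \emph{configuration of order} $K\le\infty$ consists of the following fields, defined near $\{t=0\}$ in $[0,\infty)\times\R^3$:
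\begin{itemize}
\item a Lorentzian metric $g$, locally in $\cA^2_K$, with spacelike $t$-slices;
\item functions $\sigma<\sigma_{\max}$ and $s$, and a future unit timelike field $u$, which belong to $\cA^1_K$ on $\Omega$ and satisfy \eqref{bc}.
\end{itemize}
Its \emph{initial data} are the first and second fundamental forms of $\{t=0\}$ and the values there of $\sigma$, $s$ and the tangential part of $u$. A configuration that solves \eqref{einstein} and \eqref{euler} is a \emph{development} of its data. Data are \emph{compatible to order} $K$ if they are induced by a configuration of order $K$ for which these equations and their first $K-2$ time derivatives hold at $t=0$, off $\pa B$.
\end{definition}

Compatibility only concerns Taylor coefficients at $t=0$. It contains the constraint equations and the usual corner conditions at $\pa B$, for both the fluid and the gravitational field (compare \cite{AOS,HHM}). It is plainly necessary for the existence of a development of order $K$. Our main result is the converse.

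\begin{theorem}\label{main}
Let the equation of state satisfy \eqref{eos}, with any $\alpha\ge0$.
\begin{enumerate}
\item[(i)] For each $k\le\infty$ there is $K=K(k,\alpha)$, finite when $k$ is finite, such that all data compatible to order $K$ have a development of order $k$. In particular, data have a development of infinite order if and only if they are compatible to infinite order.
\item[(ii)] There is a finite $k_0=k_0(\alpha)$ such that any two developments of order $k_0$ of the same data differ, near $\{t=0\}$, by a diffeomorphism that fixes $\{t=0\}$ pointwise and preserves $\cS$.
\item[(iii)] If $\alpha=0$ and the configuration expressing compatibility is $C^K$ up to $\cS$ from each side, then the development in \textup{(i)} is $C^k$ up to $\cS$ from each side.
\end{enumerate}
\end{theorem}

Continuous dependence, in the gauge of the proof, is given by Proposition \ref{nonlinear}(b).

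\begin{remark}
Theorem \ref{main} removes the two structural hypotheses of \cite{HHM}, namely that the fluid is barotropic and that its density is positive at the boundary. In one respect it is weaker. The theorem of \cite{HHM} propagates Sobolev norms of a fixed finite order, whereas at finite order we lose derivatives. We do not prove a finite-order statement without loss.
\end{remark}

\subsection{History and related works}
On a fixed background, the motion of a compressible liquid was constructed by Lindblad \cite{Lindblad} and Trakhinin \cite{Trakhinin} with Nash--Moser schemes. See \cite{MSW,GL} for later relativistic results, and \cite{LZ} for a recent Hadamard theory in the Newtonian case. For gases with a physical vacuum, local well-posedness is due to Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}. It was extended to Newtonian self-gravitation by Gu--Lei \cite{GuLei} and to Minkowski spacetime by Disconzi--Ifrim--Tataru \cite{DIT}.

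Less is known once Einstein's equations are included. Kind and Ehlers \cite{KE} treated spherical liquids, and Andersson, Oliynyk and Schmidt \cite{AOS} treated elastic solids. Miao and Shahshahani \cite{MS} solved the problem without symmetry for the hard phase liquid. Hao, Huo and Miao \cite{HHM} extended this to barotropic liquids with vorticity, and theirs is the result closest to ours. The gaseous bodies of Rendall \cite{Rendall} and Brauer--Karp \cite{BK} have a sound speed that is regular across the boundary, which excludes \eqref{bc}. With a physical vacuum, Makino \cite{Makino1,Makino2} constructed spherically symmetric motions near equilibrium when $\alpha$ is an integer or is large, and Disconzi and Speck have announced work in spherical symmetry \cite{DS}. We know of no earlier solution of the Cauchy problem without symmetry for a gas with physical vacuum, or for a non-barotropic liquid, coupled to Einstein's equations.

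Several of our tools are borrowed. Wave coordinates are pulled back to material coordinates as in \cite{AOS}. The linearization uses Alinhac's good unknowns \cite{Alinhac}, which here are the Eulerian variations of stellar perturbation theory \cite{FS}. The commutation of the divergence with tangential Lie derivatives is exploited in \cite{Lindblad}, and conormal spaces are used for free surfaces in \cite{MR}. We modify the state before each Newton step as Coulombel and Secchi do \cite{CSe}, and we arrange the iteration as in \cite{SR}.

Apart from standard analysis, the only result quoted in the proof of Theorem \ref{main} is the local theory in vacuum \cite[Chapter VI]{CB}. It says that vacuum data in $H^k_{loc}\times H^{k-1}_{loc}$, $k\ge4$, have a development of the corresponding regularity, unique near the initial slice up to isometry, and that solutions in wave coordinates have the domain of dependence property.

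\subsection{Main ideas for the proof}
\subsubsection{Equations in Lagrangian coordinates}
We replace $\R^3$ by a large torus $\bT^3\supset\overline B$ and label points by $y^a=(t,y^i)$, with $y^i$ constant along the flow. Then $s=s(y)$ is given. The unknown is the \emph{state} $U=(X,g,\sigma)$. Here $X^\mu(t,y)$ are the wave coordinates $x^\mu$ of the point $(t,y)$, and $g=(g_{\mu\nu})$ are the metric components in the coordinates $x^\mu$, regarded as functions of $(t,y)$. Put
\begin{gather*}
J=\det\pa X,\qquad D_\mu=\frac{\pa}{\pa x^\mu}=J^{-1}C^a_\mu\pa_a,\qquad \cG^{ab}=J^{-1}g^{\mu\nu}C^a_\mu C^b_\nu,\\
N=\sqrt{-g(\pa_tX,\pa_tX)},\qquad u=N^{-1}\pa_tX,\qquad \fp_\mu=D_\mu\sigma+\sigma\vartheta D_\mu s .
\end{gather*}
The cofactor matrix satisfies $\pa_aC^a_\mu=0$. With $H^\lambda=g^{\mu\nu}\Gamma^\lambda_{\mu\nu}$ one has
\[
-2\big(R_{\mu\nu}-\nabla_{(\mu}H_{\nu)}\big)=D_\kappa(g^{\kappa\lambda}D_\lambda g_{\mu\nu})-F_{\mu\nu}(g,Dg)
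\]
for a smooth function $F$. The reduced system is $\Phi(U)=(\Phi_G,\Phi_E,\Phi_M)=0$, where
\begin{equation}\label{reduced}
\begin{aligned}
\Phi_G&=\pa_a(\cG^{ab}\pa_bg)-JF(g,Dg)-M\mathsf S-\mathsf F &&\text{in }[0,T]\times\bT^3,\\
\Phi_{E,i}&=E_\mu\pa_iX^\mu &&\text{in }\Omega,\\
\Phi_M&=\log\big(n\sqrt{|g|}\,J/(NM)\big)&&\text{in }\Omega,
\end{aligned}
\end{equation}
and
\begin{align*}
E_\mu&=\pa_t(hu_\mu)-\tfrac12Nh\,u^\kappa u^\lambda D_\mu g_{\kappa\lambda}+N\fp_\mu,\\
\mathsf S_{\mu\nu}&=-2N|g|^{-1/2}\big(hu_\mu u_\nu+(\tfrac h2-\tfrac pn)g_{\mu\nu}\big).
\end{align*}
The function $M=r_+^\alpha\hat M(y)$ is the given particle density in the labels. The term $\mathsf F$ is fixed and is supported away from $\overline B$ and the collar. It only serves to make the problem periodic. The covector $E$ is $N$ times the left side of the last equation in \eqref{euler}, and $E_\mu\pa_tX^\mu=0$ identically. Finally, $\mathsf S$ is a smooth function of $(g,\pa_tX,\sigma,s)$.

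\subsubsection{A priori estimates}
Moving the boundary produces a singular source in the linearized Einstein equations, and for a gas the energy controls the displacement only with the degenerate weight $r^\alpha$. However, this source is the divergence of $r_+^\alpha$ times the displacement, so it can be placed in the flux of the wave equation. The coupled system then takes a weak form whose only unbounded spatial operator $\sT$ consists of a divergence and a gradient. This operator commutes with all diffeomorphisms preserving $B$. Hence the conormal energy estimates close by themselves, with no estimate for the vorticity or for normal derivatives. One normal derivative is then recovered from ordinary differential equations in $r$ and in $t$. The nonlinear problem needs no more than that.

\subsubsection{The iteration}
The good unknowns require $Dg$ and $\fp$ to be Lipschitz. This holds for solutions but not for general states. We restore it before each Newton step by a correction of the size of the error.

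\subsection{The initial data}
Compatibility imposes infinitely many conditions at $\pa B$, so one should ask how rich the class of data is. Suppose that the equation of state admits a static, spherically symmetric, isentropic star of finite radius. This is so for liquids \cite{RS} and for $0<\alpha<3$ \cite{RR}. Write the star as a configuration on a ball $B$, with metric $g_*=dr^2+\gamma_*$ in the collar.

\begin{theorem}\label{data}
Let $g_+$ be a smooth vacuum metric on $[0,1]\times(\R^3\setminus B)$, with spacelike $t$-slices, of the form $dr^2+\gamma_+$ in the collar. Let $u^0_A$ be a smooth one-form and $s^0$ a smooth function on $\pa B$. There is a finite $k_1=k_1(\alpha)$ with the following property. If $(g_+,u_A^0,s^0)$ is close enough to its static value in $C^{k_1}$ on the collar, then there are data, compatible to infinite order, which are induced by $g_+$ outside $B$ and satisfy $u_A=u_A^0$, $s=s^0$ on $\pa B$.
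\end{theorem}

Gaussian coordinates bring any nearby vacuum metric and any nearby timelike hypersurface to this form. Thus the exterior field, the shape of the body and the Taylor series of its motion can all be perturbed freely.

\subsection{Outline of the paper}
Section \ref{sec2} treats the linearized system. Section \ref{sec3} contains the iteration and the proof of Theorem \ref{main}. Theorem \ref{data} is proved in Section \ref{sec4}.

\section{A priori estimates and linear theory}\label{sec2}
Let $0<T\le1$. Fix a cutoff $\chi(r)$ supported in the collar and equal to $1$ near $r=0$. We write $\bar\pa$ for $\pa_t$ or $\pa_A$, and $z^r=z^i\pa_ir$. The order is usually omitted from $\cA^j_k$. We use the following elementary facts.
\begin{enumerate}
\item[(F1)] Up to a shift of one in the order, $f\in\cA^1$ if and only if $f=\chi f|_\cS+rf_1$ with $f|_\cS\in W^{k,\infty}(\cS)$ and $f_1\in\cA^0$. We norm $\cA^1$ by this decomposition.
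\item[(F2)] Let $f$ be regular away from $\cS$, with $\pa_rf\in|r|^{-\varkappa}\cA^0$ on one side. If $\varkappa>1$, then $f\in|r|^{1-\varkappa}\cA^0$. If $\varkappa<1$, then $f-f|_\cS\in|r|^{1-\varkappa}\cA^0$.
\item[(F3)] In the variables $(t,\log|r|,y^A)$ the space $\cA^0_k$ is $W^{k,\infty}$. A bi-Lipschitz map in $\cA^1$ that preserves each side of $\cS$ is, in these variables, a diffeomorphism whose derivatives and those of its inverse are bounded. So it preserves $\cA^0$ and $\cA^1$, and its inverse is a map of the same type.
\end{enumerate}

We assume $s\in\cA^1$ and $\hat M\in\cA^0$. A state is \emph{admissible} if
\begin{itemize}
\item $X,g\in\cA^1$, $\sigma\in r\cA^0$, and $X$ is bi-Lipschitz;
\item $J$, $\pa_tX^0$, $\sigma/r$, $\sigma_{\max}-\sigma$ and $\hat M$ have positive lower bounds;
\item the $t$-lines are uniformly timelike and the $t$-slices are uniformly spacelike.
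\end{itemize}
Since $C^r_\mu$ contains only tangential derivatives of $X$, we have:
\begin{enumerate}
\item[(F4)] In the collar, $\pa_tX$, $\pa_AX$ and $\cN^\mu=g^{\mu\nu}C^r_\nu$ form a frame with components in $\cA^1$. Moreover $\cN^\mu D_\mu=\cG^{rb}\pa_b$ and $\cG^{rr}>0$.
\end{enumerate}

A \emph{perturbation} is a triple $V=(\xi,\delta g,\delta\sigma)\in\cA^1\times\cA^1\times r\cA^0$ such that $\xi^0=0$ everywhere and $\xi=\chi\,\xi|_\cS$ outside $B$. A \emph{residual} is a triple $f=(f_G,f_E,f_M)$ with
\[
f_G\in\cA^{-1},\qquad f_E\in\cA^0\ \text{ and }\ f_E(Z)\in\cA^1\ \text{ for all spatial }Z,\qquad f_M\in\cA^0 .
\]
Here $\cA^{-1}$ consists of the distributions $f$ for which $(1-\chi)f$ and the $r$-primitive of $\chi f$ lie in $\cA^0$. It contains $\pa_a\cA^0$. We denote the norms of order $k$ in all these spaces by $|\cdot|_k$. Perturbations and residuals are always extended by zero to $t<0$ and measured on $t\le T$. So they vanish at $t=0$ to the corresponding order, and the interpolation inequalities given by (F3) hold for them uniformly in $T$.

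The map $\Phi$ is built from smooth functions of quantities in $\cA^0$, and $\Phi_E(Z)$ is a smooth function of quantities in $\cA^1$. Hence there is an absolute constant $\ell_0$ such that, on bounded sets of admissible states,
\begin{equation}\label{taylor}
|\Phi(U+V)-\Phi(U)|_k\le C|V|_{k+\ell_0},\qquad |\Phi(U+V)-\Phi(U)-\Phi'(U)V|_k\le C|V|_{k+\ell_0}^2 .
\end{equation}

We record tame estimates by the following convention. Fix $k\ge0$ and $\Lambda\ge1$. We say that $f=O(\eps)$, with \emph{reserve} $m$, if
\[
|f|_j\le C\eps\Lambda^{(j-m)_+}\qquad\text{for }0\le j\le k+m .
\]
Such bounds multiply, and they are preserved by smooth functions. In particular \eqref{taylor} has an analogue in this notation. A conormal derivative lowers the reserve by one. Each argument below lowers it by an amount that depends only on $\alpha$. An implication between such bounds will therefore mean that, for some $\ell(\alpha)$, reserve $m\ge\ell(\alpha)$ in the hypotheses gives reserve $m-\ell(\alpha)$ in the conclusion. The constants never depend on $\Lambda$, $\eps$ or $T$.

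For a perturbation $V$ put $z^a=C^a_\mu\xi^\mu$ and
\begin{equation}\label{L}
LV=\Phi'(U)V-\big(\pa_a(z^a\Phi_G/J),\ E_\mu\pa_i\xi^\mu,\ 0\big).
\end{equation}
Thus $L=\Phi'(U)$ when $U$ is a solution. This section is devoted to the following result.

\begin{proposition}\label{linear}
Let $U=O(1)$ be admissible, and suppose that $Dg$ and $\fp$ are $O(1)$ in $\cA^1$. For every residual $f=O(\eps)$ there is exactly one perturbation $V$ with $LV=f$, and $V=O(\eps)$.
\end{proposition}

We keep these hypotheses until the end of the section.

\subsection{The linearized equations}
We write $\lin(\cdots)$ for a linear combination with coefficients that are $O(1)$ in $\cA^0$, and $\lin_1(\cdots)$ if they are $O(1)$ in $\cA^1$. Let $w=r$ if $\alpha>0$ and $w=1$ if $\alpha=0$. Put $\hat\sigma=\sigma/r$ and $\Pi_{\mu\nu}=g_{\mu\nu}+u_\mu u_\nu$. The good unknowns are
\begin{equation}\label{good}
\dot g=\delta g-\xi^\mu D_\mu g,\qquad q=N(\delta\sigma-\xi^\mu\fp_\mu),\qquad v^i=\hat\sigma^\alpha z^i .
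\end{equation}
Since $J\xi=z^a\pa_aX$ and $\xi^0=0$, we have $\xi=\lin(v)$ and $z^0=\lin(v)$ in $\Omega$. Define
\[
a_{ij}=\frac{h\,\Pi(\pa_iX,\pa_jX)}{\hat\sigma^\alpha NJ},\qquad b_i=\frac{u_\mu\pa_iX^\mu}{N},\qquad c=\frac{w\hat\sigma^\alpha J\,\pa_\sigma n}{Nn}.
\]
These are $O(1)$ in $\cA^0$, and $c$ has a positive lower bound. Because $\eta\le1$,
\begin{equation}\label{positive}
a_{ij}-\frac wc\,b_ib_j=\frac{h}{\hat\sigma^\alpha NJ}\big(g(\pa_iX,\pa_jX)+(1-\eta^2)N^2b_ib_j\big)
\end{equation}
is uniformly positive definite.

\begin{lemma}\label{equations}
The equation $LV=f$ is equivalent to
\begin{align}
\pa_a\big(\cG^{ab}\pa_b\dot g+\lin(\dot g)+r_+^\alpha\lin(v)\big)+\lin(\dot g,\pa\dot g)+r_+^\alpha\lin(v,\pa_tv,q)&=f_G,\label{LG}\\
\pa_t(a_{ij}\pa_tv^j+b_iq)+\pa_iq+\lin(v,\pa_tv,q,\dot g,\pa\dot g)&=f_{E,i},\label{LE}\\
\frac cw\,q+b_j\pa_tv^j+r^{-\alpha}\pa_i(r^\alpha v^i)+\lin(v,\dot g)&=\hat\sigma^\alpha Jf_M.\label{LM}
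\end{align}
In the inner collar put $\omega_A=\Pi(\pa_AX,\xi)$. Then $\xi=\lin_1(\omega,z^r)$, and the tangential components of \eqref{LE} can be written as
\begin{equation}\label{LT}
\pa_t^2\omega_A=\lin_1\big(\omega,\pa_t\omega,z^r,\pa_tz^r,q,\bar\pa q,\dot g,\bar\pa\dot g,f_{E,A}\big).
\end{equation}
\end{lemma}

\begin{proof}
We write $\delta$ for the variation at fixed $(t,y)$. We have
\[
\delta J=JD_\lambda\xi^\lambda,\qquad \delta C^a_\mu=C^a_\mu D_\lambda\xi^\lambda-C^a_\lambda D_\mu\xi^\lambda,\qquad \delta(D_\mu g)=D_\mu\dot g+\xi^\lambda D_\lambda D_\mu g .
\]
The last formula uses that $g$ is $C^{1,1}$ as a function of $x$. Hence any smooth function $F$ of $(g,Dg)$ satisfies $\delta F=\dot F+\xi^\lambda D_\lambda F$, where $\dot F$ is its differential applied to $(\dot g,D\dot g)$. With $\cP^\mu=g^{\mu\nu}D_\nu g$, it follows that
\begin{align*}
\delta(JF)&=J\dot F+\pa_a(z^aF),\\
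\delta(C^a_\mu\cP^\mu)&=C^a_\mu\dot\cP^\mu+z^aD_\mu\cP^\mu+C^a_\mu D_\lambda(\xi^\lambda\cP^\mu-\xi^\mu\cP^\lambda).
\end{align*}
The last term is divergence free, by antisymmetry. On the support of $\xi$ we have $J(D_\mu\cP^\mu-F)=\Phi_G+M\mathsf S$. Therefore
\[
\delta\Phi_G-\pa_a(z^a\Phi_G/J)=\pa_a\big(C^a_\mu\dot\cP^\mu+M\mathsf Sz^a/J\big)-J\dot F-M\delta\mathsf S .
\]
Since $\delta\mathsf S=\lin(\delta g,\pa_t\xi,\delta\sigma)$, this is \eqref{LG}.

Next,
\[
\Phi_{E,i}=\pa_t(hu_\mu)\pa_iX^\mu-\tfrac12Nhu^\kappa u^\lambda\pa_ig_{\kappa\lambda}+N(\pa_i\sigma+\sigma\vartheta\pa_is).
\]
Vary this expression and substitute $\delta g=\dot g+\xi^\mu D_\mu g$ and $\delta\sigma=q/N+\xi^\mu\fp_\mu$. The terms containing $\pa_i\xi^\mu$ add up to exactly $E_\mu\pa_i\xi^\mu$. Also
\[
\delta(hu_\mu)=\frac hN\Pi_{\mu\nu}\pa_t\xi^\nu+\frac{u_\mu}Nq+\lin_1(\xi,\dot g).
\]
We obtain
\begin{equation}\label{LE0}
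\begin{aligned}
\delta\Phi_{E,i}-E_\mu\pa_i\xi^\mu={}&\pa_t\Big(\frac hN\Pi(\pa_iX,\pa_t\xi)+b_iq\Big)+\pa_iq-\tfrac12Nhu^\kappa u^\lambda\pa_i\dot g_{\kappa\lambda}\\
&+\lin(\xi,\pa_t\xi,q,\dot g,\pa_t\dot g).
\end{aligned}
\end{equation}
Each coefficient in the last term is a sum of products $f_1\pa_if_2$ with $f_1,f_2\in\cA^1$. This is where the hypothesis on $Dg$ and $\fp$ is used. Inserting $J\xi=z^a\pa_aX$ and using $\Pi(\cdot,\pa_tX)=0$ gives \eqref{LE}.

In the direction $\pa_A$, all coefficients of \eqref{LE0} lie in $\cA^1$. If $z^r=0$ and $\omega=0$, then $\xi$ is parallel to $\pa_tX$, and $\xi^0=0$ forces $\xi=0$. So $\xi=\lin_1(\omega,z^r)$, and \eqref{LT} follows.

Finally, $\delta N=-u_\mu\pa_t\xi^\mu+\lin(\delta g)$ gives
\[
J\delta\Phi_M=J\frac{\pa_\sigma n}{n}\delta\sigma+\pa_az^a+\frac JNu_\mu\pa_t\xi^\mu+\lin(\delta g).
\]
The second and third terms add up to $\pa_iz^i+b_j\pa_tz^j+\lin(v)$, because $u_\mu\pa_tX^\mu=-N$ makes $\pa_tz^0$ cancel. Since $\pa_\sigma n/n-\alpha/\sigma$ is smooth and $\pa_t\sigma/\sigma\in\cA^0$,
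\[
J\frac{\pa_\sigma n}{n}\,\xi^\mu\fp_\mu=\alpha\frac{z^i\pa_i\sigma}{\sigma}+\lin(v).
\]
Multiplying by $\hat\sigma^\alpha$ gives \eqref{LM}.
\end{proof}

The covector $\fp\in\cA^1$ annihilates $\pa_tX$ and $\pa_AX$ on $\cS$. So there is a function $\sa=O(1)$ on $\cS$ such that, in the inner collar,
\begin{equation}\label{taylorcoef}
N\fp_\mu-\sa\,C^r_\mu\in r\cA^0,\qquad N\pa_r\sigma-\sa J\in r\cA^0 .
\end{equation}
The second relation is the first one contracted with $\pa_rX$. Integrating it and letting $r\to0$ shows that $\sa\sup(J/N)\ge\inf\hat\sigma>0$. The first relation gives
\begin{equation}\label{LB}
N\delta\sigma=q+\sa z^r+r\lin(\xi).
\end{equation}
Hence the condition $\delta\sigma|_\cS=0$ reads $q=-\sa z^r$ on $\cS$.

\subsection{Energy estimates}
Consider the Hilbert spaces
\[
H_0=L^2(B,r^\alpha dy)\times L^2(\bT^3),\qquad H_1=L^2(B,wr^\alpha dy)\times L^2(\pa B)\times L^2(\bT^3),
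\]
with vector values where appropriate. For $\bu=(v,\dot g)\in H_0$ put $\sT\bu=(\tau,\tau_\pa,\nabla\dot g)$, where
\begin{equation}\label{div}
\pa_i(r_+^\alpha v^i)=r_+^\alpha\tau+\tau_\pa\,dS\quad\text{in }\mathcal D'(\bT^3).
\end{equation}
We require $\tau_\pa=0$ if $\alpha>0$. Let $\mathcal V$ be the set of $\bu$ for which $\sT\bu\in H_1$. Since $\int_Br^\alpha w^{-1}dy<\infty$, we have $r_+^\alpha\tau\in L^1$, and $\sT$ is closed. Smooth pairs belong to $\mathcal V$, and for them $\tau_\pa=v^r$ when $\alpha=0$. By mollification, every Lipschitz function $q$ satisfies
\begin{equation}\label{parts}
\int_Br^\alpha v^i\pa_iq=-\int_Br^\alpha\tau q-\int_{\pa B}\tau_\pa q\qquad\text{for all }\bu\in\mathcal V .
\end{equation}

Use \eqref{LM} to eliminate $q$. Test \eqref{LE} and the negative of \eqref{LG} with $\phi\in\mathcal V$, using \eqref{parts} and $q=-\sa z^r$ on $\cS$. With $'=\pa_t$ and $\bU=(\bu,\bu',\sT\bu)$, the result is
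\begin{equation}\label{weak}
\frac d{dt}\langle\mathsf A\bu'-\mathsf B^*\sT\bu,\phi\rangle+\langle\mathsf C\sT\bu+\mathsf B\bu'+\mathsf K\bu,\sT\phi\rangle+\langle\mathsf L\bU,\phi\rangle=\langle\mathsf f_0,\phi\rangle+\langle\mathsf f_1,\sT\phi\rangle,
\end{equation}
where
\[
\mathsf A=\diag\Big(a_{ij}-\frac wcb_ib_j,\,-\cG^{00}\Big),\quad \mathsf B\bu=(c^{-1}b_jv^j,0,\cG^{i0}\dot g),\quad \mathsf C=\diag(c^{-1},\sa,\cG^{ij}).
\]
The operators $\mathsf A$ and $\mathsf C$ are symmetric and uniformly positive, by \eqref{positive} and admissibility. The operators $\mathsf K$ and $\mathsf L$ collect the terms marked $\lin$. They are bounded multiplication operators, because $w\lesssim1$ and the fluid variables enter \eqref{LG} only with the factor $r_+^\alpha$. The sources $\mathsf f_0,\mathsf f_1$ are $O(\eps)$ in $\cA^0$.

\begin{lemma}\label{energy}
Equation \eqref{weak} has a solution vanishing for $t\le0$, which is unique among those with $\pa_t\bU\in L^2_t$. The norms $\sup_t\sum_{|\beta|\le j}\|Z^\beta\bU\|$ satisfy the bounds that define $O(\eps)$.
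\end{lemma}

\begin{proof}
Take $\phi=\bu'$. The two terms containing $\langle\mathsf B\bu',\sT\bu'\rangle$ cancel. Integrate $\langle\mathsf K\bu-\mathsf f_1,\sT\bu'\rangle$ by parts in time. Gronwall's inequality for the energy $\langle\mathsf A\bu',\bu'\rangle+\langle\mathsf C\sT\bu,\sT\bu\rangle+\|\bu\|^2$ then gives
\begin{equation}\label{basic}
\|\bU(t)\|^2\le C\int_0^t\big(\|\mathsf f_0\|^2+\|\mathsf f_1'\|^2\big).
\end{equation}
The constant depends only on the coefficients and their first time derivatives. This proves uniqueness.

Let $Z_1,\dots,Z_d$ be the spatial generators, and let $\varphi_\zeta=e^{\zeta_1Z_1}\circ\dots\circ e^{\zeta_dZ_d}$ for $\zeta\in[-1,1]^d$. Pull back $r_+^\alpha v$ as a vector density, $\dot g$ as a scalar, the right side of \eqref{div} as a density, and $\nabla\dot g$ as a one-form. As $r\circ\varphi_\zeta/r$ is smooth and positive, these pull-backs are isomorphisms of $H_0$ and $H_1$, and they commute with $\sT$. They transform \eqref{weak} into an equation of the same form with the same $\sT$. Its coefficients and sources are the old ones composed with $\varphi_\zeta$ and multiplied by fixed smooth matrices. Their derivatives in $(t,\zeta)$ are therefore bounded by the conormal norms.

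Solve this family of equations by the Galerkin method, with a basis of $\mathcal V$ independent of $(t,\zeta)$. The approximate solutions can be differentiated in $(t,\zeta)$. Let $e_j(t)$ be the supremum over $\zeta$ of the norms of the derivatives of $\bU$ of order at most $j$. Let $m_j$ and $\mathsf f_{(j)}$ be the corresponding suprema over $(t,\zeta)$ for the coefficients and the sources.

A derivative $\pa^\beta\bu$ solves \eqref{weak} with additional sources. These have the form $\pa^{\beta'}\mathsf M\,\pa^{\beta-\beta'}\bU$, with $\beta'\ne0$ and $\mathsf M$ a coefficient, and they are differentiated at most once in time on the right side of \eqref{basic}. Hence
\[
e_j(t)^2\le C\int_0^t\Big(\mathsf f_{(j+1)}+\sum_{i=1}^{j+1}m_i\,e_{j+1-i}\Big)^2 .
\]
Gronwall's inequality removes the term $i=1$. Suppose that the coefficients and sources have reserve $m\ge1$. For $2\le i\le j+1$ we have $(i-m)_++(j+2-i-m)_+\le(j+1-m)_+$. So, by induction, $e_j\le C\eps\Lambda^{(j+1-m)_+}$.

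These bounds pass to the weak limit. By uniqueness, the solution with parameter $\zeta$ is the pull-back of the solution with $\zeta=0$. Its $\zeta$-derivatives at $\zeta=0$ are the ordered products of Lie derivatives along the $Z_i$, and these control all conormal derivatives.
\end{proof}

\subsection{Normal derivatives}
Let $(v,\dot g)$ be given by Lemma \ref{energy}, and define $q$ by \eqref{LM}. Then \eqref{LG} and \eqref{LE} hold. Define $\xi$ and $\delta\sigma$ in $\Omega$ by \eqref{good} and $\xi^0=0$.

\begin{lemma}\label{normal}
We have $\dot g,\xi\in\cA^1$ and $\delta\sigma\in r\cA^0$, each with the bound $O(\eps)$.
\end{lemma}

\begin{proof}
All inclusions below hold with the bound $O(\eps)$. Apply Sobolev's inequality on unit balls in the variables $(\log|r|,y^A)$. This gives
\[
v,q\in r^{-(\alpha+1)/2}\cA^0,\qquad \pa\dot g\in|r|^{-1/2}\cA^0,
\]
and then $\dot g\in\cA^0$ by (F2). Only the collar requires further work.

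\textbf{Step 1: $v,q\in\cA^0$.} Suppose that $v,q\in r^{-\varkappa}\cA^0$, where $\frac12\le\varkappa<\alpha+1$ and $\varkappa\ne1$. Put $\varkappa'=(\varkappa-1)_+$. The normal component of \eqref{LE} gives $\pa_rq\in r^{-\varkappa}\cA^0$, so $q\in r^{-\varkappa'}\cA^0$.

If $\alpha>0$, equation \eqref{LM} now gives $\pa_r(r^\alpha v^r)\in r^{\alpha-1-\varkappa'}\cA^0$, which is integrable. By \eqref{div} and $\tau_\pa=0$, the function $r^\alpha v^r$ vanishes on $\cS$. Hence $v^r\in r^{-\varkappa'}\cA^0$. If $\alpha=0$, then $\varkappa<1$ and $\pa_rv^r\in r^{-\varkappa}\cA^0$, with the same conclusion.

Now \eqref{LT} is a linear ordinary differential equation in $t$, with zero data and with source in $r^{-\varkappa'}\cA^0$. Gronwall's inequality at each $y$, with the induction used in Lemma \ref{energy}, gives $\omega\in r^{-\varkappa'}\cA^0$. Therefore $v,q\in r^{-\varkappa'}\cA^0$.

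Start from a non-integer $\varkappa\in[\frac{\alpha+1}2,\alpha+1)$ and repeat this argument, replacing an exponent in $(0,\frac12)$ by $\frac12$. We reach the exponent $0$ in at most $\alpha+2$ steps.

\textbf{Step 2: $\dot g,q\in\cA^1$.} On each side of $\cS$, equation \eqref{LG} has the form $\pa_r(\cG^{rr}\pa_r\dot g+\cA^0)\in|r|^{-1/2}\cA^0$. So $\pa_r\dot g\in\cA^0$. Since $\dot g\in H^1$, it has no jump, and $\dot g\in\cA^1$. Then \eqref{LE} gives $q\in\cA^1$.

\textbf{Step 3: $z^r\in\cA^1$, and $q=-\sa z^r$ on $\cS$.} If $\alpha=0$, the first claim follows from \eqref{LM}. The second follows by comparing \eqref{weak} with \eqref{LE} and \eqref{parts}.

Let $\alpha>0$. By \eqref{taylorcoef}, modulo $r^\alpha\cA^0$,
\[
r^\alpha\frac cw\equiv\alpha\sigma^{\alpha-1}\frac JN\equiv\sa^{-1}\pa_r\sigma^\alpha .
\]
Since $q-q|_\cS\in r\cA^0$, equation \eqref{LM} becomes
\[
\pa_r\big(\sigma^\alpha(z^r+\sa^{-1}q|_\cS)\big)\in r^\alpha\cA^0 .
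\]
Integrating from $r=0$ gives $z^r+\sa^{-1}q|_\cS\in r\cA^0$, which proves both claims.

\textbf{Step 4.} By Step 3 and \eqref{LB}, $\delta\sigma\in r\cA^0$. The coefficients and the source of \eqref{LT} now lie in $\cA^1$. Hence so do $\omega$ and $\xi=\lin_1(\omega,z^r)$.
\end{proof}

\subsection{Proof of Proposition \ref{linear}}
Take $\dot g$, $\xi$ and $\delta\sigma$ from Lemma \ref{normal}. Extend $\xi$ by $\chi\,\xi|_\cS$ outside $B$, and put $\delta g=\dot g+\xi^\mu D_\mu g\in\cA^1$. Then $V=O(\eps)$, and $LV=f$ by Lemma \ref{equations}.

Conversely, let $V$ be any perturbation with $LV=f$. Then $q$ and $z^r$ are Lipschitz, and $\tau\in w^{-1}\cA^0$. So $(v,\dot g)$ and its time derivatives lie in $\mathcal V$. By \eqref{parts} and \eqref{LB} it solves \eqref{weak}, and uniqueness follows from Lemma \ref{energy}. \qed

\medskip
If the fluid variables are omitted, the same proof solves a scalar wave equation in $\cA^1$. We use this once below.

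\section{Iteration and proof of the main theorem}\label{sec3}
An \emph{approximate solution of order} $K$ is an admissible state $U_0$ such that $U_0$, $s$, $\hat M$, $\mathsf F$ and the residual $\Phi(U_0)$ have finite norms of order $K$. Recall that the residual is extended by zero to $t<0$. In particular $|\Phi(U_0)|_{k}\le C_kT$ for $k<K$.

\begin{proposition}\label{nonlinear}
There is an integer $\ell=\ell(\alpha)$ with the following properties.
\begin{enumerate}
\item[(a)] Let $U_0$ be an approximate solution of order $K\ge22\ell$. For small $T$ there is a perturbation $W$ with $\Phi(U_0+W)=0$, and $|W|_k<\infty$ whenever $4k\le K-2\ell$. This solution has $Dg,\fp\in\cA^1$.
\item[(b)] Let $U_0+W$ and $\tilde U_0+\tilde W$ be two solutions, with all fields bounded to order $8\ell$. Let $\Delta$ be the distance of order $2\ell$ between $(U_0,s,\hat M,\mathsf F)$ and the corresponding fields of the second solution. Then $|W-\tilde W|_0\le C\Delta$ for small $T$.
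\end{enumerate}
\end{proposition}

\subsection{The Newton step}
\begin{lemma}\label{newton}
Let $U=O(1)$ be admissible, with $\Phi(U)=O(\eps)$ and $\eps$ small. There is a perturbation $V=O(\eps)$, independent of $k$ and $\Lambda$, such that $\Phi(U+V)=O(\eps^2)$. If $\Phi(U)=0$, then $Dg$ and $\fp$ are $O(1)$ in $\cA^1$.
\end{lemma}

\begin{proof}
We first make two corrections. Each is $O(\eps)$ in $r\cA^0$, so the bound $\Phi=O(\eps)$ persists.

Near $\cS$ write $\Phi_G=\pa_re$, with $e=O(\eps)$ in $\cA^0$. Add to $g$ the function
\[
\varsigma=-\chi\int_0^re/\cG^{rr}\,dr' .
\]
The flux $\cG^{ab}\pa_bg$ changes by $\cG^{ar}\pa_r\varsigma$, plus a term that is $O(\eps)$ in $r\cA^0$. Hence the new $\Phi_G$ is $O(\eps)$ in $\cA^0$, and not only in $\cA^{-1}$. It follows that $\pa_r(\cG^{rb}\pa_bg)\in\cA^0$ across $\cS$, that is, $\cN^\mu D_\mu g\in\cA^1$. By (F4), $Dg=O(1)$ in $\cA^1$.

Next add to $\sigma$ the function
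\[
\varsigma'=-\chi\int_0^rE_\mu\cN^\mu/(N\cG^{rr})\,dr' .
\]
This keeps $\Phi_G=O(\eps)$ in $\cA^0$. It changes $E_\mu\cN^\mu$ by $N\cG^{rr}\pa_r\varsigma'$, plus a term that is $O(\eps)$ in $r\cA^0$. So the new $E_\mu\cN^\mu$ is $O(\eps)$ in $r\cA^0$. The other components of $E$ in the frame (F4) are $0$ and $\Phi_{E,A}$. Thus $E=O(\eps)$ in $\cA^1$, and the definition of $E$ gives $\fp=O(1)$ in $\cA^1$. Both corrections vanish if $\Phi(U)=0$, which proves the last claim.

At the corrected state, solve $LV_1=-\Phi$ by Proposition \ref{linear}. We have $\Phi_G=O(\eps)$ in $\cA^0$ and $E=O(\eps)$ in $\cA^1$. So the terms subtracted in \eqref{L} are $O(\eps^2)$ as residuals, and so is the Taylor remainder. Let $V$ be the sum of $V_1$ and the two corrections.
\end{proof}

We now fix $\ell\ge\ell_0$ larger than the total loss of reserve in Proposition \ref{linear} and Lemma \ref{newton}, plus $\ell_0$. Let $U=U_0+W$, where $|W|_\ell$ and $\eps:=|\Phi(U)|_\ell$ are small. Leibniz's rule and interpolation give $|\Phi(U)|_k\le C_k(1+|W|_{k+\ell})$ for $k+\ell\le K$. Apply Lemma \ref{newton} first with $k=0$ and $\Lambda=1$. Then apply it with
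\[
\Lambda^k=1+|W|_{k+\ell}+\eps^{-1}|\Phi(U)|_{k+\ell},
\]
for which the hypotheses hold with reserve $\ell$, by interpolation. We find
\begin{equation}\label{step}
|V|_{\ell_0}\le C\eps,\qquad|\Phi(U+V)|_0\le C\eps^2,\qquad|V|_k\le C_k(1+|W|_{k+2\ell})\quad(k+2\ell\le K).
\end{equation}

\subsection{Proof of Proposition \ref{nonlinear}}
There are smoothing operators $S_\theta$ on perturbations such that, uniformly in $T$,
\[
|S_\theta V|_k\le C\theta^{k-i}|V|_i,\qquad|V-S_\theta V|_i\le C\theta^{i-k}|V|_k\qquad(i\le k).
\]
To construct them, decompose as in (F1) and use a partition of unity. Then convolve, in the variables of (F3), with a Schwartz kernel that is supported in $t\ge0$, has integral one, and has vanishing higher moments.

(a) Let $W_0=0$ and $\theta_{j+1}=\theta_j^{3/2}$. Put $W_{j+1}=W_j+S_{\theta_j}V_j$, where $V_j$ is the Newton step at $U_0+W_j$. We claim that
\begin{equation}\label{induct}
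\eps_j:=|\Phi(U_0+W_j)|_\ell\le\theta_j^{-2\ell},
\end{equation}
provided $\theta_0$ is large and then $T$ is small. For $j=0$ this follows from $\eps_0\le CT$.

Suppose that \eqref{induct} holds up to $j$. Then $|S_{\theta_i}V_i|_\ell\le C\theta_i^{-\ell}$ for $i\le j$, so $|W_{j+1}|_\ell$ is small. By \eqref{step},
\[
1+|W_{i+1}|_{k+2\ell}\le C_k\theta_i^{2\ell}(1+|W_i|_{k+2\ell}).
\]
Since $7\ell<\frac32\cdot5\ell$, this yields
\begin{equation}\label{high}
|W_i|_{k+2\ell}+|V_i|_k\le C_k\theta_i^{5\ell}.
\end{equation}
For $k=20\ell$ the constant is independent of $\theta_0$, once $\theta_0$ is large. By \eqref{taylor}, \eqref{step} and \eqref{high},
\[
|\Phi(U_0+W_{j+1})|_0\le C\eps_j^2+C|V_j-S_{\theta_j}V_j|_{\ell_0}\le C\theta_j^{-4\ell},\qquad|\Phi(U_0+W_{j+1})|_{20\ell}\le C\theta_j^{15\ell/2}.
\]
Interpolation gives $\eps_{j+1}\le C\theta_j^{-3.4\ell}\le\theta_{j+1}^{-2\ell}$. This proves \eqref{induct}.

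The increments are $O(\theta_j^{-2\ell})$ at order $0$, and $O(\theta_j^{5\ell})$ at every order $k\le K-2\ell$. So they are summable at order $k/4$, and the limit is a solution. The last claim is part of Lemma \ref{newton}.

(b) Put $U=U_0+W$ and $V=\tilde W-W$. Then $|\Phi(U+V)|_\ell\le C\Delta$, and $L=\Phi'(U)$. Proposition \ref{linear}, \eqref{taylor} and interpolation give
\[
|V|_0\le C|\Phi'(U)V|_\ell\le C\Delta+C|V|_{2\ell}^2\le C\Delta+C|V|_0^{3/2}|V|_{8\ell}^{1/2}.
\]
Since $|V|_0\le CT$, the last term can be absorbed for small $T$. \qed

\subsection{Proof of Theorem \ref{main}}
By \emph{large order} we mean an order that depends only on $K$ and $\alpha$, tends to infinity with $K$, and is infinite if $K=\infty$. In part (ii), $k_0$ plays the role of $K$. All fields below are regular to large order. A field is \emph{flat} if it vanishes to large order at $t=0$. Borel sums are finite sums when $K<\infty$.

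Since $\cS$ is timelike, there is a smooth timelike vector field tangent to it. Using its flow, we may assume that $\pa_t$ is timelike.

\textbf{Step 1: Approximate wave coordinates.} Let $g$ be the metric of the configuration that expresses compatibility. We seek $x^\mu=y^\mu+f^\mu$ such that $\square_gx^\mu$ is flat. Put $F_0=-\square_gy^\mu\in\cA^1$. In the collar define
\[
f_j=\int_0^r\!\!\int_0^{r'}F_j/g^{rr},\qquad F_{j+1}=F_j-\square_gf_j .
\]
By induction, $F_j\in|r|^j\cA^0\cap\cA^1$ and $f_j\in|r|^{j+2}\cA^0\cap\cA^3$. Choose $\delta_j\to0$ fast enough. Then $\sum\chi(r/\delta_j)f_j$ lies in $\cA^3$, is small in $C^1$, and solves $\square_gf=F_0$ up to an error that vanishes to large order on $\cS$.

Remove this error at $t=0$ by a Taylor series in $t$ with zero Cauchy data. Each coefficient involves finitely many derivatives of the error, so it also vanishes to large order on $\pa B$. A second Borel sum gives the required chart $x\in\cA^3$.

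\textbf{Step 2: The approximate solution.} Extend $u/u^t$ outside $B$ as $\pa_t+\chi(r/\delta)(u/u^t-\pa_t)|_\cS$, which is timelike for small $\delta$. This vector field lies in $\cA^1$ and is tangent to $\cS$. Its flow $\Psi_0$ is a map as in (F3). Indeed, the field has bounded derivatives in the logarithmic variables, and $\pa\Psi_0$ solves a linear equation with coefficients in $\cA^0$. Put
\[
U_0=(x\circ\Psi_0,\ g_{\mu\nu}\circ\Psi_0,\ \sigma\circ\Psi_0),
\]
where $g_{\mu\nu}$ are the components in the chart $x$. Take $s$ from the data, and define $M$ by $\Phi_M(U_0)|_{t=0}=0$. For small $t$ the state $U_0$ is admissible and has $Dg\in\cA^1$. So $\Phi_G(U_0)\in\cA^0$, with no singular part on $\cS$. By compatibility and Step 1, $\Phi(U_0)$ is flat.

Let $B_R$ be a ball containing $\overline B$ and the collar well inside it. Outside $B_{R+1}$, interpolate $X_0$ with the identity and $g_0$ with the Minkowski metric, and regard the result as periodic. This preserves admissibility, since the causal conditions are convex in the metric. Choose $\mathsf F$, supported outside $B_R$, so that $\Phi_G(U_0)=0$ outside $B_{R+1}$ and $\Phi(U_0)$ remains flat. Proposition \ref{nonlinear}(a) now gives a solution $U=U_0+W$, with $W$ flat.

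\textbf{Step 3: Recovering Einstein's equations.} In the coordinates $x=X(t,y)$ the metric is $C^{1,1}$, and \eqref{euler} holds. On $\cS$ the normal flux of $T_{\mu\nu}$ vanishes, because $p=0$ and $u$ is tangent. Thus $\nabla^\mu T_{\mu\nu}=0$ in distributions across $\cS$. The contracted Bianchi identity holds in distributions for $C^{1,1}$ metrics, by mollification. Taking the divergence of the reduced equations over $B_R$, we get
\[
\square_gH_\nu+R_\nu{}^\mu H_\mu=0 .
\]
The field $H$ lies in $\cA^1$ and is flat, by Step 1. In particular $\pa_tH$ is Lipschitz, so the usual energy identity on truncated cones is valid. Hence $H=0$, and \eqref{einstein} holds near $\{0\}\times B_R$.

To return to the coordinates of Definition \ref{def}, put
\[
Y=x+\chi(r)\,\big((X-X_0)\circ\Psi_0^{-1}\big)\big|_\cS .
\]
Then $Y\in\cA^3$, $Y-x$ is flat, and $Y(\cS)=X(\cS)$. The map $Y^{-1}\circ X$ is as in (F3). So $g_{\mu\nu}$, $Dg$, $\sigma$, $s$ and $u$ lie in $\cA^1$ in the chart $Y$, and the pulled-back metric lies in $\cA^2$. This solution has the prescribed data over $B_R$. Gluing it to the vacuum development of the exterior data proves (i).

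\textbf{Step 4: One-sided regularity for liquids.} Under the hypothesis of (iii), Steps 1 and 2 produce $U_0$, $s$ and $M$ that are smooth to large order on each side of $\cS$. So is $X$ outside $B$. Let $\cA^j_\pm$ denote the spaces on the two sides, and suppose that $U\in\cA^j_\pm$ for some $j\ge1$.

The equation $\Phi_G=0$ gives $\cG^{rb}\pa_bg\in\cA^j_\pm$, and so $Dg\in\cA^j_\pm$ by (F4). The equations $E=0$ and $\Phi_M=0$ give $\fp,J\in\cA^j_+$. Now differentiate $\Phi_{E,A}=0$ in $r$. This is the computation that led to \eqref{LT}, applied to $V=\pa_rU$, for which
\[
\dot g=0,\qquad z^r=J,\qquad q=-N\sigma\vartheta\pa_rs .
\]
The only additional terms are multiples of derivatives of the known functions $s$ and $X^0=X_0^0$. We obtain a linear differential equation in $t$ for $\Pi(\pa_AX,\pa_rX)$, with coefficients, source and data in $\cA^j_+$. So $\pa_rX\in\cA^j_+$. Then $\pa_rg=\pa_rX^\mu D_\mu g$ and $\pa_r\sigma$ have the same regularity, and $U\in\cA^{j+1}_\pm$. Induction on $j$ proves (iii).

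\textbf{Step 5: Uniqueness of the Taylor series.} Consider two developments of the same data, labelled $1$ and $2$. Off $\pa B$ the initial slice is non-characteristic, so the data determine the Taylor series of a solution in Gaussian normal coordinates. Hence there is a Taylor series $\Psi$ in $t$, with coefficients defined off $\pa B$ and equal to the identity at $t=0$, that pulls the first solution back to the second. It satisfies
\begin{equation}\label{christ}
\pa_a\pa_b\Psi^c=(\Gamma_2)^e_{ab}\,\pa_e\Psi^c-\big((\Gamma_1)^c_{ef}\circ\Psi\big)\,\pa_a\Psi^e\pa_b\Psi^f,\qquad\Gamma_1,\Gamma_2\in\cA^1 .
\end{equation}

We claim that the coefficients of $\pa\Psi$ lie in $\cA^1$. At $t=0$ this holds because $\pa\Psi$ maps one unit normal to the other. Suppose that it holds through $t^j$. Then the coefficients of $\Psi$ through $t^{j+1}$ lie in $\cA^1$.

By \eqref{euler}, $d\sigma_1$ is Lipschitz, so \eqref{bc} makes $\pa_r\sigma_1$ bounded below near $\cS$. The identity $\sigma_1\circ\Psi=\sigma_2$ then shows, one coefficient at a time, that the coefficients of $r\circ\Psi$ through $t^{j+1}$ are $O(r)$ in $B$. Being in $\cA^1$, they lie in $r\cA^0$ on both sides. Thus each $\pa_r$ in the chain rule for $\Gamma_1\circ\Psi$ comes with a factor $r$, and the coefficients of $\Gamma_1\circ\Psi$ through $t^{j+1}$ lie in $\cA^1$. Equation \eqref{christ} with $\pa_a=\pa_t$ completes the induction.

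By \eqref{christ} again, the coefficients of $\Psi$ lie in $\cA^3$. Their Borel sum is a diffeomorphism in $\cA^3$ that preserves $\cS$. After pulling back by it, we may assume that the difference of the two developments is flat.

\textbf{Step 6: Uniqueness.} The chart $x$ of Step 1 and the state $U_0$ of Step 2 now serve for both developments. Over $B_{R+2}$, solve $\square_{g_i}f_i=-\square_{g_i}x$ with $f_i$ flat, by the scalar version of Proposition \ref{linear} after a periodic extension. Then $f_i\in\cA^1$, and solving the equation for $\pa_r^2f_i$ gives $f_i\in\cA^3$. So $x_i=x+f_i$ are exact wave coordinates for $g_i$.

Give the label $(t,y)$, $y\in B$, to the point on the flow line through $(0,y)$ at which $x_i^0=X_0^0(t,y)$. Let $X_i(t,y)$ be its wave coordinates, and extend $X_i-X_0$ outside $B$ by the rule for perturbations. By (F3), we obtain two solutions $U_1,U_2$ of \eqref{reduced} over $B_{R+2}$, which differ from $U_0$ by flat perturbations.

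By the domain of dependence property in vacuum, they agree for small $t$ on $B_{R+1}\setminus B_R$. So they have a common periodic extension outside $B_{R+1}$, with a common $\mathsf F$. Proposition \ref{nonlinear}(b), with $U_1$ as the approximate solution and $\Delta=0$, gives $U_1=U_2$ for small $t$. Hence $x_1^{-1}\circ x_2$ is the required diffeomorphism near $\{0\}\times B_R$. It extends to the exterior by uniqueness in vacuum. This proves (ii). \qed

\section{Construction of compatible data}\label{sec4}
\begin{proof}[Proof of Theorem \ref{data}]
The static star solves ordinary differential equations in $r$ with bounded right sides. Its mass is positive, so $\pa_r\sigma>0$ at the surface. Applying $r\pa_r$ repeatedly to these equations shows that it is a configuration of infinite order. Let $\delta$ be the distance from $(g_+,u^0_A,s^0)$ to the static values in $C^{k_1}$.

\textbf{Step 1: Expansion at the boundary.} In the inner collar we seek $g=dr^2+\gamma$. We work with formal power series in $t$ whose coefficients are conormal of infinite order. Given $(\gamma,\sigma,u_r)\in\cA^2\times r\cA^0\times r\cA^0$, define a new triple as follows.
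\begin{enumerate}
\item Solve $u(s)=0$ and the $A$-components of the momentum equation for $(u_A,s)\in\cA^1$, as series in $t$ with initial values $(u^0_A,s^0)$. The component $u_t$ is fixed by normalization.
\item Obtain the new $\sigma$ by integrating from $r=0$ the normal component
\[
\pa_r\sigma=\tfrac12h\,(\pa_r\gamma)(u,u)-u(hu_r)-\sigma\vartheta\pa_rs .
\]
\item Using the new $\sigma$, obtain the new $u_r\in r\cA^0$ by integrating from $r=0$
\[
\pa_r(\sqrt{|\gamma|}\,nu^r)=-\pa_t(\sqrt{|\gamma|}\,nu^t)-\pa_A(\sqrt{|\gamma|}\,nu^A).
\]
\item Using the new $\sigma$, obtain the new $\gamma$ from the tangential components of the equation for the Ricci tensor. These express $\pa_r^2\gamma$ through $\gamma$, $\pa_r\gamma$, tangential derivatives of $\gamma$, and the fluid. Integrate them twice, with the values of $\gamma_+$ and $\pa_r\gamma_+$ at $r=0$.
\end{enumerate}

Suppose that two inputs differ by an element of $r^{j+1}\cA^0\times r^j\cA^0\times r^j\cA^0$, with $j\ge1$. Then $(u_A,s)$ changes by $r^j\cA^0$, so the new $\sigma$ changes by $r^{j+1}\cA^0$. Hence $n$ changes by $r^{\alpha+j}\cA^0$. So the new $u_r$ changes by $r^{j+1}\cA^0$ and the new $\gamma$ by $r^{j+2}\cA^0$. Each iteration therefore gains one power of $r$.

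Start from the static star, adding to $\gamma_*$ a function affine in $r$ so that it matches $\gamma_+$ to first order at $r=0$. The static star is a fixed point when $\delta=0$. So, for any fixed $j_0$ and for $k_1$ large, the first $j_0$ differences of iterates are $O(\delta)$ in the weighted spaces above, for any fixed number of Taylor coefficients and conormal derivatives. In particular $\sigma/r$ stays positive at $t=0$. The later iterates are needed only as germs at $r=0$. Sum their differences with cutoffs $\chi(r/\delta_j)$ so thin that they too contribute $O(\delta)$, and then take a Borel sum in $t$.

We obtain a configuration in the collar that extends $g_+$, with metric in $\cA^2_\infty$. The errors in (1)--(4) have Taylor coefficients that are $O(r^\infty)$. If $j_0=j_0(\alpha)$ is large, the finitely many coefficients needed below are also $O(\delta r^{\alpha+1})$. The same holds for the remaining component of the momentum equation, whose contraction with $u$ is a multiple of $u(s)$.

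Let $\mathcal Z_\mu$ be the $r\mu$-components of the error in \eqref{einstein}. They vanish at $r=0$. Indeed, $T_{r\mu}=0$ there, and by the Gauss--Codazzi equations the corresponding components of the Einstein tensor agree with those of $g_+$. The Bianchi identity gives
\[
\pa_r\mathcal Z=\lin(\mathcal Z,\bar\pa\mathcal Z)+\text{(the previous errors and their tangential derivatives)}.
\]
Repeated integration from $r=0$ shows that $\mathcal Z$ satisfies the same bounds as the other errors.

\textbf{Step 2: Solving the constraints.} Join this configuration to the static interior by a cutoff near the inner edge of the collar. The errors in the constraint equations in $B$ are then $O(\delta r^{\alpha+1})$, and they are $O(r^\infty)$ with all derivatives.

Let $\nu$ be the unit normal of $\{t=0\}$, and consider the map $(\sigma/w,u)\mapsto r^{-\alpha}T(\nu,\cdot)$. At $u=\nu$ its differential is block diagonal, with blocks $r^{-\alpha}wh\pa_\sigma n$ and $-r^{-\alpha}nh$ times the spatial metric. So it is uniformly invertible near the static values. By the implicit function theorem, the constraints can be solved exactly by changing $(\sigma,u)$ alone. The change is $O(\delta r)$, and it is $O(r^\infty)$ with all derivatives. In particular \eqref{bc} persists.

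\textbf{Step 3: Compatibility.} Keep the lapse and shift of the configuration. In $B$, compute the Taylor series in $t$ of the solution with the corrected data, using \eqref{euler} and the spatial components of the equation for the Ricci tensor. The constraints propagate to all orders, by the Bianchi identity. Each step of the recursion involves finitely many derivatives and finitely many negative powers of $r$. So the new Taylor coefficients differ from the old ones by smooth functions that vanish to infinite order on $\pa B$. Adding a Borel sum of these differences gives a configuration of infinite order that satisfies all the equations to infinite order at $t=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alinhac} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989).
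\bibitem{AOS} L. Andersson, T. Oliynyk and B. Schmidt, Dynamical compact elastic bodies in general relativity, Arch. Ration. Mech. Anal. 220 (2016).
\bibitem{BK} U. Brauer and L. Karp, Local existence of solutions of self gravitating relativistic perfect fluids, Comm. Math. Phys. 325 (2014).
\bibitem{CB} Y. Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University Press, 2009.
\bibitem{CSe} J.-F. Coulombel and P. Secchi, Nonlinear compressible vortex sheets in two space dimensions, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem{DIT} M. Disconzi, M. Ifrim and D. Tataru, The relativistic Euler equations with a physical vacuum boundary: Hadamard local well-posedness, rough solutions, and continuation criterion, Arch. Ration. Mech. Anal. 245 (2022).
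\bibitem{DS} M. Disconzi (joint work with J. Speck), The Einstein--Euler system with a physical vacuum boundary in spherical symmetry, lecture at CMSA, Harvard University, November 2024.
\bibitem{FS} J. Friedman and B. Schutz, On the stability of relativistic systems, Astrophys. J. 200 (1975).
\bibitem{GL} D. Ginsberg and H. Lindblad, On the local well-posedness for the relativistic Euler equations for a liquid body, arXiv:2109.01899.
\bibitem{GuLei} X. Gu and Z. Lei, Local well-posedness of the three dimensional compressible Euler--Poisson equations with physical vacuum, J. Math. Pures Appl. 105 (2016).
\bibitem{HHM} Z. Hao, W. Huo and S. Miao, Well-posedness for the free boundary barotropic fluid model in general relativity, arXiv:2410.01616.
\bibitem{JM} J. Jang and N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, Comm. Pure Appl. Math. 68 (2015).
\bibitem{KE} S. Kind and J. Ehlers, Initial-boundary value problem for the spherically symmetric Einstein equations for a perfect fluid, Classical Quantum Gravity 10 (1993).
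\bibitem{Lindblad} H. Lindblad, Well posedness for the motion of a compressible liquid with free surface boundary, Comm. Math. Phys. 260 (2005).
\bibitem{LZ} T. Luo and R. Zhang, Hadamard local well-posedness for compressible liquids with a free surface, arXiv:2609.40163.
\bibitem{Makino1} T. Makino, On spherically symmetric solutions of the Einstein--Euler equations, arXiv:1410.1234.
\bibitem{Makino2} T. Makino, An application of the Nash--Moser theorem to the vacuum boundary problem of gaseous stars, arXiv:1603.00569.
\bibitem{MR} N. Masmoudi and F. Rousset, Uniform regularity and vanishing viscosity limit for the free surface Navier--Stokes equations, Arch. Ration. Mech. Anal. 223 (2017).
\bibitem{MS} S. Miao and S. Shahshahani, Well-posedness for the free boundary hard phase model in general relativity, arXiv:2112.05285.
\bibitem{MSW} S. Miao, S. Shahshahani and S. Wu, Well-posedness of the free boundary hard phase fluids in Minkowski background and its Newtonian limit, arXiv:2003.02987.
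\bibitem{RR} T. Ramming and G. Rein, Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the non-relativistic and relativistic case: a simple proof for finite extension, arXiv:1203.2590.
\bibitem{Rendall} A. Rendall, The initial value problem for a class of general relativistic fluid bodies, J. Math. Phys. 33 (1992).
\bibitem{RS} A. Rendall and B. Schmidt, Existence and properties of spherically symmetric static fluid bodies with a given equation of state, Classical Quantum Gravity 8 (1991).
\bibitem{SR} X. Saint Raymond, A simple Nash--Moser implicit function theorem, Enseign. Math. 35 (1989).
\bibitem{Trakhinin} Y. Trakhinin, Local existence for the free boundary problem for nonrelativistic and relativistic compressible Euler equations with a vacuum boundary condition, Comm. Pure Appl. Math. 62 (2009).
\end{thebibliography}
\end{document}
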